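\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Art}{\mathrm{Art}}
\newcommand{\Cl}{\mathrm{Cl}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\inv}{\mathrm{inv}}
\newcommand{\sg}{\mathrm{sg}}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{mydef}[lemma]{Definition}

\title{\sffamily\bfseries A short proof of Stevenhagen's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
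\maketitle

\begin{abstract}
Koymans and Pagano \cite{KP} proved that the negative Pell equation is soluble with the frequency predicted by Stevenhagen \cite{Stevenhagen}. We give a much shorter proof. The narrow $2$-class groups of all fields in the family are read off from one array of Fox derivatives. A single reciprocity law and the Cauchy--Schwarz inequality then reduce the equidistribution of the higher Artin pairings to the prime ideal theorem.
\end{abstract}

\section{Introduction}
The equation $x^2-dy^2=1$ was studied by Brahmagupta, Bhaskara II, Fermat and Brouncker, and Lagrange showed that it has non-trivial integral solutions for every squarefree $d>1$. Its companion, the negative Pell equation
\begin{equation}
\label{ePell}
x^2-dy^2=-1, \qquad x,y\in\Z,
\end{equation}
is far less predictable. It has no solution if $d$ has a prime factor congruent to $3$ modulo $4$. Let $\cD$ be the set of positive squarefree integers without such a factor, and let $\cD^-$ consist of the $d\in\cD$ for which (\ref{ePell}) has a solution. Write $\cD(X)$ and $\cD^-(X)$ for the elements of these sets below $X$.

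Nagell \cite{Nagell} expected $\cD^-$ to have a density in $\cD$ strictly between $0$ and $1$. Stevenhagen \cite{Stevenhagen} predicted the value $1-\alpha$, where
\[
\alpha=\prod_{j\text{ odd}}(1-2^{-j})=0.41942\ldots
\]
Fouvry and Kl\"uners \cite{FK} found the distribution of the $4$-rank of the narrow class group in the family $\cD$, and placed the lower and upper density of $\cD^-$ between $\alpha$ and $2/3$. The gap was narrowed in several papers, among them \cite{CKMP,KP3}. Koymans and Pagano \cite{KP} closed it by extending the method of Smith \cite{Smith}. The purpose of this paper is to give a new proof of their theorem.

\begin{theorem}
\label{tPell}
The ratio $|\cD^-(X)|/|\cD(X)|$ tends to $1-\alpha$ as $X\to\infty$.
\end{theorem}

As in \cite{KP}, the task is to show that the $k$-th Artin pairing of $\Q(\sqrt d)$ is equidistributed for every $k\geq2$. We keep Smith's idea of varying a few prime factors of $d$ and summing the pairing over the resulting cubes. Three changes shorten the argument.

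The first concerns the cocycles that compute the Artin pairing. They exist only for some $d$, and much of \cite{Smith,KP} is spent on finding cubes where they exist and are compatible. We work on a free group, where cocycles always exist. This expresses the $k$-th pairing through $O((\log\log X)^{k+1})$ coefficients, each of which is an everywhere defined function of at most $k+1$ prime factors of $d$. We then fix the value of every coefficient that does not involve all of the varying primes.

The second is that we never count the integers satisfying these conditions. Each condition omits a variable, so the Cauchy--Schwarz inequality removes it. What remains is a sum of a quadratic Hecke character over primes. The saving is $\exp(-\kappa(\log X)^{1/5})$ for some $\kappa>0$, which is enough to sum trivially over all the values that were fixed. We therefore need no additive systems, no Ramsey theory, no covering by small product spaces and no equidistribution theorem for matrices of Legendre symbols. Our characters have no Siegel zeroes.

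The third concerns the difficulties special to $\cD$, namely the pairing with $(\sqrt d)$ and the diagonal of the pairing. In \cite{KP} these require a higher R\'edei reciprocity law, a separate vanishing theorem for a spin symbol, and the theory of profitable triples. Here they are dealt with by one application of Hilbert reciprocity, which shows that a certain bilinear symbol is alternating. The same computation covers $k=2$, for which \cite{KP} appeals to \cite{CKMP}.

Besides class field theory, we use the $4$-rank distribution of \cite{FK} and a few classical analytic estimates, which are stated where they are needed. No result of \cite{CKMP,KP,Smith} is used. For each fixed $k$ our equidistribution theorem (Theorem \ref{tArt}) saves a power of $\log X$. We have not tracked the dependence on $k$, so unlike \cite{KP} our argument does not provide a rate of convergence in Theorem \ref{tPell}.

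Many ingredients are due to others. Proposition \ref{pDescent} is a form of the presentation of pro-$2$ Galois groups by Fr\"ohlich and Koch, see \cite[Chapter 11]{Koch}. The description of class groups by Fox derivatives of Frobenius elements is Morishita's \cite{Morishita}. Expansion maps, genericity and variable indices come from \cite{Smith}. Theorem \ref{tRec} is modelled on the reciprocity and spin theorems of \cite{KP3,KP}, which are related to \cite[Section 12]{FIMR}. The insight that expansion maps attached to $-1$ govern the diagonal also belongs to \cite{KP}.

On the analytic side, Smith \cite{Smith2} has already dispensed with Ramsey theory by other means, and Koymans and Smith \cite{KS} proved a trilinear estimate for R\'edei symbols of the same nature as our Theorem \ref{tUniform}. The work closest in method is Shen's paper \cite{Shen} on central values over function fields, which builds on Koymans--Pagano--Shusterman \cite{KPS}. Cocycles on a free pro-$2$ group and the removal of lifting conditions by two rounds of Cauchy--Schwarz both appear in \cite{Shen}. That paper needs only off-diagonal pairings, which correspond to our case I.

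\subsection{Notation and conventions}
\begin{itemize}
\item We put $[r]=\{1,\dots,r\}$ and $R=(1,\dots,1)\in\FF_2^r$. The symbol $\EE$ denotes an average over a finite set.
\item The real number $X$ is large and $\cL=\log X$. We recall the classical estimate $|\cD(X)|\asymp X\cL^{-1/2}$.
\item We let $\cP$ be the set of primes $p<X$ with $p\not\equiv3\bmod4$, and $\cP^*=\cP\cup\{-1\}$.
\item An element $d>1$ of $\cD$ is identified with the tuple $x=(x_1,\dots,x_r)$ of its prime factors in increasing order. We always put $x_0=-1$.
\item For a field $K$ and $a\in K^*$, we write $\chi_a\colon G_K\to\FF_2$ for the character attached to $K(\sqrt a)$. Local invariants of classes in $H^2(G_K,\FF_2)$ are taken in $\FF_2$. All homomorphisms are continuous.
\item Implied constants may depend on the integers $k$ and $n$. So may the constant $\kappa>0$, whose value can change between occurrences. A quantity is \emph{negligible} if it is $O(\exp(-\kappa\cL^{1/5}))$.
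\end{itemize}

\section{Preliminaries}
Let $\cG$ be the Galois group of the maximal pro-$2$ extension of $\Q$ unramified outside $\cP$ and $\infty$. For $p\in\cP$ let $\cG_p$ be the maximal pro-$2$ quotient of $G_{\Q_p}$. Fix embeddings $\overline\Q\to\overline{\Q}_p$, and hence maps $\cG_p\to\cG$.

For odd $p\in\cP$ choose an inertia element $\sigma_p\in\cG_p$ with $\chi_p(\sigma_p)=1$, and a Frobenius lift $\tau_p$ with $\chi_p(\tau_p)=0$. In $\cG_2$ choose inertia elements $\sigma_{-1},\sigma_2$ dual to $\chi_{-1},\chi_2$, and a Frobenius lift $\tau_2$ on which both characters vanish. We call these two or three elements the \emph{generators at $p$}. By Kummer theory they are a basis of the Frattini quotient of $\cG_p$. The inertia subgroup of $\cG_p$ is the normal closure of the $\sigma$'s, because the quotient by this closure is procyclic and surjects onto $\Z_2$. If $\chi,\chi'$ are quadratic characters of $\cG_p$ and $\chi'$ is unramified, then
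\begin{equation}
\label{eLocal}
\inv_p(\chi\cup\chi')=\chi(\sigma_p)\chi'(\tau_p),
\end{equation}
since $\chi_a(\sigma_p)$ is the parity of the valuation of $a\in\Q_p^*$.

The characters $\chi_v$ with $v\in\cP^*$ form a basis of $\mathrm{Hom}(\cG,\FF_2)$, and the $\sigma_v$ are dual to them. Hence the free pro-$2$ group $\cF$ on the symbols $\sigma_v$, $v\in\cP^*$, surjects onto $\cG$. We fix a preimage in $\cF$ of each $\tau_p$, again called $\tau_p$, and a preimage $\tau_{-1}$ of a complex conjugation.

\begin{prop}
\label{pDescent}
Let $\rho\colon\cF\to H$ be a homomorphism to a finite $2$-group. Suppose for each $p\in\cP$ that $\rho$ either kills the $\sigma$'s at $p$, or maps all generators at $p$ into an elementary abelian subgroup. Then $\rho$ factors through $\cG$, and the image of the inertia group at $p$ is generated by the images of the $\sigma$'s at $p$.
\end{prop}

\begin{proof}
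Under either assumption there is a homomorphism $\rho_p\colon\cG_p\to H$ that agrees with $\rho$ on the generators at $p$, and it maps inertia as stated. We show that $\rho$ factors through $\cG$ by induction on $|H|$. Let $Z\subseteq H$ be central of order $2$, so that $\rho$ induces $\bar\rho\colon\cG\to H/Z$. The obstruction to lifting $\bar\rho$ to a homomorphism $G_\Q\to H$ lies in $H^2(G_\Q,\FF_2)=\mathrm{Br}(\Q)[2]$. It vanishes at $p\in\cP$ because $\rho_p$ is a local lift, and at the other primes because $\bar\rho$ is unramified there. A Brauer class that vanishes at all places but one is zero, so a lift exists.

Twisting this lift by finitely many $\chi_p$ with $p\notin\cP$ makes it unramified outside $\cP$ and $\infty$. A further twist by characters $\chi_v$ with $v\in\cP^*$ makes it agree with $\rho$ on every $\sigma_v$, and therefore on $\cF$.
\end{proof}

\subsection{Fox derivatives}
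Let $\Gamma=\Gal(\Q(\sqrt v:v\in\cP^*)/\Q)$. The images of the $\sigma_v$ are a basis of $\Gamma$. For $v\in\cP^*$, the Fox derivative $\partial_v\colon\cF\to\Z_2[\Gamma]$ is the unique continuous map with
\[
\partial_v(gh)=\partial_v(g)+g\,\partial_v(h),\qquad \partial_v(\sigma_v)=1,\qquad \partial_v(\sigma_u)=0\text{ for }u\neq v.
\]
It exists because $\cF$ is free and $\Z_2[\Gamma]\rtimes\Gamma$ is a pro-$2$ group. For $u,v\in\cP^*$ we define coefficients $\mu_{u,v}(U)\in\Z_2$ by
\begin{equation}
\label{eMu}
\partial_v(\tau_u)=\sum_{U\subseteq\cP^*}\mu_{u,v}(U)\prod_{w\in U}(\sigma_w-1).
\end{equation}
Modulo $2$ the augmentation of $\partial_v$ is $\chi_v$, so $\mu_{u,v}(\varnothing)\equiv\chi_v(\tau_u)\bmod2$.

Let $d=x_1\cdots x_r\in\cD(X)$. For $0\leq i,j\leq r$ and $J\subseteq[r]$ put
\[
\mu_{i,j}^J(x)=\mu_{x_i,x_j}(\{x_l:l\in J\}).
\]
Let $\delta_i\in\{0,1\}$ represent $\chi_d(\tau_{x_i})$, so that $\delta_0=0$. We define a matrix $M(x)$, with rows indexed by $0\leq i\leq r$ and columns by $1\leq j\leq r$, by
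\begin{equation}
\label{eM}
M(x)_{i,j}=-\delta_i\mathbf 1_{i=j}+\sum_{J\subseteq[r]}(-2)^{|J|}\mu_{i,j}^J(x).
\end{equation}
Deleting row $0$ and reducing modulo $2$ gives the \emph{R\'edei matrix} of $x$. Its off-diagonal entries are the Kronecker symbols $(x_j/x_i)$ written additively, and its rows sum to zero. It is symmetric by quadratic reciprocity. We write $V(x)\subseteq\FF_2^r$ for its kernel.

\subsection{The Artin pairing}
Let $\Cl$ be the $2$-part of the narrow class group of $\Q(\sqrt d)$, and let $\mathfrak p_i$ be the prime above $x_i$. By genus theory the maps
\[
\FF_2^r\to\Cl[2],\quad b\mapsto\mathfrak b=\prod_i\mathfrak p_i^{b_i},\qquad\qquad \FF_2^r\to\mathrm{Hom}(\Cl,\FF_2),\quad a\mapsto\sum_ja_j\chi_{x_j}
\]
are surjective with kernels of order $2$. The second kernel is $\{0,R\}$. The first is $\{0,R\}$ exactly when $(\sqrt d)$ is narrowly principal, that is, when $d\in\cD^-$.

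For $k\geq1$ let $A_k(x)$ be the space of $b$ with $\mathfrak b\in2^{k-1}\Cl$. Let $B_k(x)$ be the space of $a$ whose character is the reduction of some $\psi\colon\Cl\to\Z/2^k\Z$. The $k$-th Artin pairing is
\[
\Art_{k,x}\colon A_k(x)\times B_k(x)\to\FF_2,\qquad \psi(\mathfrak b)=2^{k-1}\Art_{k,x}(b,a).
\]
Writing $\Cl$ as a sum of cyclic groups, one sees that it is well defined, that its left and right kernels are $A_{k+1}(x)$ and $B_{k+1}(x)$, and that $\dim A_k(x)=\dim B_k(x)=1+\mathrm{rk}_{2^k}\Cl$. Every $A_k(x)$ contains the kernel of $b\mapsto\mathfrak b$. Therefore
\begin{equation}
\label{eCriterion}
\text{if }\dim A_k(x)=1,\text{ then }\quad d\in\cD^-\iff R\in A_k(x).
\end{equation}

\begin{prop}
\label{pArt}
A vector $a\in\FF_2^r$ lies in $B_k(x)$ if and only if it has a lift $\tilde a\in\Z_2^r$ with $M(x)\tilde a\equiv0\bmod2^{k-1}$. For any such lift, the reduction $(e_0,\dots,e_r)$ of $2^{1-k}M(x)\tilde a$ modulo $2$ satisfies
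\[
e_0=\sum_{i=1}^re_i,\qquad\Art_{k,x}(b,a)=\sum_{i=1}^rb_ie_i\quad\text{for all }b\in A_k(x).
\]
\end{prop}

\begin{proof}
Extend $\sg=(-1)^{\chi_d}$ to a ring homomorphism $\Z_2[\Gamma]\to\Z_2$. Given $\tilde a\in\Z_2^r$, let
\[
\rho=(\psi,\sg)\colon\cF\to\Z/2^k\Z\rtimes\{\pm1\}
\]
send $\sigma_{x_j}$ to $(\tilde a_j,-1)$ for $j\in[r]$ and kill the other $\sigma_v$. Then $\psi=\sum_j\tilde a_j\,\sg\circ\partial_{x_j}$, which reduces to $\sum_j\tilde a_j\chi_{x_j}$ modulo $2$. Put $\varphi_i=\tau_{x_i}\sigma_{x_i}^{\delta_i}$. Equations (\ref{eMu}) and (\ref{eM}) give
\[
\rho(\varphi_i)=((M(x)\tilde a)_i,1)\qquad(0\leq i\leq r).
\]
For $i\geq1$ the element $\varphi_i$ is a Frobenius at $\mathfrak p_i$. The complex conjugation $\varphi_0$ corresponds under the Artin map to the narrow class of $(\sqrt d)=\mathfrak p_1\cdots\mathfrak p_r$.

Suppose that $\tilde a$ lifts $a$ and that $M(x)\tilde a\equiv0\bmod2^{k-1}$. Then every $\rho(\varphi_i)$ is central of order at most $2$, so Proposition \ref{pDescent} applies. It shows that $\psi$ restricts to a character of $G_{\Q(\sqrt d)}$ that is unramified at all finite places. Hence $a\in B_k(x)$, and the description of the $\varphi_i$ yields both formulas.

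Conversely, let $a\in B_k(x)$ and choose $\psi\colon\Cl\to\Z/2^k\Z$ accordingly. The Galois group over $\Q$ of the class field of $\Cl$ is $\Cl\rtimes\langle\sigma_{x_1}\rangle$, where $\sigma_{x_1}$ is an involution acting by inversion. So $\psi$ extends to a homomorphism $\rho$ with $\rho(\sigma_{x_1})=(a_1,-1)$. This map kills every $\sigma_v$ that fixes $\sqrt d$, so it comes from some $\tilde a$. The reduction of $\tilde a$ is $a$ or $a+R$, and the first coordinate shows that it is $a$. As the classes of the $\varphi_i$ lie in $\Cl[2]$, we have $2M(x)\tilde a\equiv0\bmod2^k$.
\end{proof}

The case $k=1$ recovers R\'edei's theorem that $A_2(x)=B_2(x)=V(x)$.

\subsection{Expansion maps}
A \emph{cube} indexed by a finite set $T$ is a product $C=\prod_{i\in T}\{p_i,p_i'\}$ formed from $2|T|$ distinct odd primes in $\cP$, such that each $m_i=p_ip_i'$ is $1$ modulo $8$ and is a square modulo $p_j$ and $p_j'$ for all $j\neq i$. For $J\subseteq T$ we write $C_J$ for the product over $i\in J$.

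Put $K_C=\Q(\sqrt{m_i}:i\in T)$ and $G=\Gal(K_C/\Q)$. The places $2$ and $\infty$ split completely in $K_C$. The elements $\sigma_{p_i}$ and $\sigma_{p_i'}$ have the same image $\gamma_i\in G$, and all other $\sigma_v$ have trivial image. Set
\[
\gamma=\prod_{i\in T}\gamma_i,\qquad \cN=\prod_{i\in T}(\gamma_i-1)=\sum_{g\in G}g\in\FF_2[G].
\]
Let $y$ and $z$ be products of distinct elements of $\cP^*$. We write $v\mid z$ if $v$ is one of the factors, so $-1\mid z$ means $z<0$. For $J\subseteq T$ define
\[
[y,z]_J=\sum_{u\mid y}\sum_{v\mid z}\sum_{U\in C_J}\mu_{u,v}(U)\in\FF_2,
\]
where a point of $C_J$ is regarded as a set of primes. This symbol is bilinear in the square classes of $y$ and $z$. Let $\partial^C_z\colon\cF\to\FF_2[G]$ be the map induced by $\sum_{v\mid z}\partial_v$, and let $\phi_z^g\colon\cF\to\FF_2$ be its coefficient at $g\in G$. Since $(\gamma_i-1)^2=0$ in $\FF_2[G]$, equation (\ref{eMu}) gives
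\begin{equation}
\label{eExpand}
\partial_z^C(\tau_u)=\sum_{J\subseteq T}[u,z]_J\prod_{i\in J}(\gamma_i-1),\qquad [u,z]_\varnothing=\chi_z(\tau_u),\qquad [u,z]_T=\phi_z^\gamma(\tau_u).
\end{equation}

\begin{mydef}
\label{dAdm}
We call $z$ \emph{admissible} for $C$ if
\begin{itemize}
\item[(i)] every prime dividing $z$ splits completely in $K_C$;
\item[(ii)] $[p_i,z]_J=[p_i',z]_J=0$ for all $i\in T$ and $J\subseteq T-\{i\}$;
\item[(iii)] $[-1,z]_J=0$ for all $\varnothing\neq J\subsetneq T$.
\end{itemize}
\end{mydef}

The admissible square classes form a group. For such $z$, the map $\phi_z^\gamma$ is an expansion map in Smith's sense.

\begin{prop}
\label{pExp}
Let $z$ be admissible for $C$.
\begin{itemize}
\item[(a)] The homomorphism $\rho_z\colon\cF\to\FF_2[G]\rtimes G$ given by $h\mapsto(\partial_z^C(h),h)$ factors through $\cG$. Inertia at $p_i$ and at $p_i'$ has image $\langle(0,\gamma_i)\rangle$. Inertia at a prime ramifying in $\Q(\sqrt z)$ has image $\langle(1,1)\rangle$. All other primes are unramified.
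\item[(b)] Each $\phi_z^g$ restricts to a quadratic character of $G_{K_C}$, and $\phi_z^g(h\tau h^{-1})=\phi_z^{hg}(\tau)$ for $h\in G_\Q$ and $\tau\in G_{K_C}$. This character is ramified at exactly one prime of $K_C$ above each prime ramifying in $\Q(\sqrt z)$, and at no other finite place.
\end{itemize}
\end{prop}

\begin{proof}
We verify the hypothesis of Proposition \ref{pDescent}. If $p=2$ or $p\mid z$, then $p$ splits completely in $K_C$, so the generators at $p$ map into $\FF_2[G]$. If $p\in\{p_i,p_i'\}$, then $\rho_z(\sigma_p)=(0,\gamma_i)$. Moreover $\tau_p$ maps into $\langle\gamma_i\rangle\subseteq G$ by the definition of a cube, and $\partial_z^C(\tau_p)$ is fixed by $\gamma_i$ by (ii) and (\ref{eExpand}). So $\rho_z(\sigma_p)$ and $\rho_z(\tau_p)$ generate an elementary abelian group. For every other $p$ we have $\rho_z(\sigma_p)=1$. This proves (a). Part (b) follows from (a) and the identity $\partial_z^C(h\tau h^{-1})=h\,\partial_z^C(\tau)$.
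\end{proof}

\section{Higher R\'edei reciprocity}
\subsection{Statement of the reciprocity law}
Fix a primitive root modulo each odd $q\in\cP$. For a prime $p\neq q$ with discrete logarithm $e$, put $\eta(p,q)=\lfloor e/2\rfloor\bmod2$. If $p/p'$ is a square modulo $q$, then $\eta(p,q)+\eta(p',q)$ vanishes exactly when $p/p'$ is a fourth power modulo $q$.

\begin{theorem}
\label{tRec}
Let $C$ be a cube indexed by $T\neq\varnothing$, and let $y$ and $z$ be admissible for $C$.
\begin{itemize}
\item[(a)] We have $[y,z]_T=[z,y]_T$.
\item[(b)] If $|T|\geq2$, then $[z,z]_T=0$.
\item[(c)] If $C=\{p,p'\}$ and $z$ is odd and positive, then $[z,z]_T=\sum_{q\mid z}(\eta(p,q)+\eta(p',q))$.
\end{itemize}
\end{theorem}

\subsection{\texorpdfstring{Proof of Theorem \ref{tRec}}{Proof of Theorem 3.1}}
Write $K=K_C$ and let $L$ be the fixed field of $\gamma$. The group $W=\FF_2[\langle\gamma\rangle]\rtimes\langle\gamma\rangle$ is dihedral of order $8$. Keeping only the coefficients of $1$ and $\gamma$ in $\rho_z$ gives a homomorphism $G_L\to W$. The dihedral group of order $16$ is a central extension of $W$, and we let $\theta\in H^2(G_L,\FF_2)$ be the pullback of its class. (This is the norm of $\phi_z^1$ in the sense of Evens \cite{Evens}.)

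The two Klein four subgroups of $W$ are
\[
W_1=\langle(1,1),(\gamma,1)\rangle,\qquad W_2=\langle(0,\gamma),(1+\gamma,\gamma)\rangle.
\]
In both, the displayed generators are reflections and lift to involutions, while their product lifts to an element of order $4$. So on both subgroups the extension class is the cup product of the two coordinate characters. In particular $\theta$ restricts to $\phi_z^1\cup\phi_z^\gamma$ on $G_K$.

For each place $v$ of $\Q$, let $\theta_v$ be the sum of the invariants of $\theta$ at the places of $L$ above $v$. If $v$ splits completely in $K$, these places correspond to the cosets of $\langle\gamma\rangle$ in $G$, and Proposition \ref{pExp}(b) gives
\begin{equation}
\label{eSplit}
\theta_v=\sum_{g\in G/\langle\gamma\rangle}\inv_v(\phi_z^g\cup\phi_z^{g\gamma}).
\end{equation}

\emph{The prime $2$ and the primes dividing $z$.} Let $p$ be such a prime. For $g\neq1$ the restriction of $\phi_z^g$ to $\cG_p$ is unramified. Hence only the trivial coset contributes to (\ref{eSplit}), and (\ref{eLocal}) gives
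\[
\theta_p=\phi_z^1(\sigma_p)\phi_z^\gamma(\tau_p)=\mathbf 1_{p\mid z}\,[p,z]_T.
\]

\emph{The infinite place.} By condition (iii) of Definition \ref{dAdm} we have $\partial_z^C(\tau_{-1})=\mathbf 1_{z<0}+[-1,z]_T\,\cN$. The trivial coset therefore contributes $(\mathbf 1_{z<0}+1)[-1,z]_T$ to (\ref{eSplit}), and every other coset contributes $[-1,z]_T$. Thus
\[
\theta_\infty=(\mathbf 1_{z<0}+2^{|T|-1})\,[-1,z]_T.
\]

\emph{The primes of the cube.} Let $p\in\{p_i,p_i'\}$. If $|T|\geq2$, then $\gamma_i\notin\langle\gamma\rangle$. By Proposition \ref{pExp}(a) the restriction of $\rho_z$ to $G_L$ is then unramified above $p$, so $\theta_p=0$. If $|T|=1$, then $L=\Q$ and $\partial_z^C(\tau_p)=[p,z]_T(1+\gamma)$. Hence $\cG_p$ maps into $W_2$. The image of $\sigma_p$ is the first generator, and the image of $\tau_p$ has second coordinate $[p,z]_T$. So (\ref{eLocal}) gives $\theta_p=[p,z]_T$.

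At the remaining primes $\rho_z$ is unramified and $\theta_p=0$. Hilbert reciprocity now yields
\begin{equation}
\label{eQuad}
[z,z]_T=\begin{cases}0&\text{if }|T|\geq2,\\ {[-pp',z]_T}&\text{if }C=\{p,p'\}.\end{cases}
\end{equation}
This proves (b). In both cases the quadratic form $z\mapsto[z,z]_T$ is linear on the admissible square classes, which proves (a).

For (c), put $\xi=\sqrt{p/p'}\in K$ and apply Hilbert reciprocity to $\chi_\xi\cup\phi_z^1$ over $K$. The element $\xi$ is negative at exactly one real place, which contributes $[-1,z]_T$. It has odd valuation at the primes above $p$ and $p'$. There $\phi_z^1$ is unramified, and the contributions are $[p,z]_T$ and $[p',z]_T$. At all other primes $\xi$ is a unit, so only those where $\phi_z^1$ ramifies contribute. There is one of these above each $q\mid z$. It contributes the quadratic residue symbol of $\xi$, which is $\eta(p,q)+\eta(p',q)$. Comparing with (\ref{eQuad}) gives (c). \qed

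\section{Reflection principles}
From now on we fix $k\geq2$. In this section we compute the sum of the $k$-th Artin pairing over a cube.

\subsection{Blocks}
\begin{mydef}
\label{dBlock}
Let $S\subseteq[r]$ have $k$ or $k+1$ elements. A coefficient $\mu_{i,j}^J$ with $0\leq i,j\leq r$ is of \emph{lower order} if $|J|\leq k-1$ and $S\not\subseteq J\cup\{i,j\}$. A \emph{block} is a set $E\subseteq\cD(X)$ of integers with $r$ prime factors, with $x_i$ odd for $i\in S$, on which the following are constant:
\begin{itemize}
\item the primes $x_i$ for $i\notin S$, and the residues $x_i\bmod8$ for $i\in S$;
\item the R\'edei matrix;
\item all coefficients of lower order, taken modulo $2^k$.
\end{itemize}
\end{mydef}

We view $E$ as a set of tuples indexed by $S$. Suppose that a product of two-element sets lies in $E$, or in the projection $\pi_{S'}(E)$ to the coordinates in some $S'\subseteq S$. Then it is a cube, by the first two conditions. For $h,h'\colon E\to\FF_2$ we write $h\sim h'$ if $h$ and $h'$ have the same sum over every cube $C\subseteq E$. For distinct $i,j\in S\cup\{0\}$ we define the \emph{leading coefficient}
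\[
\nu_{i,j}=\mu_{i,j}^{S-\{i,j\}}\bmod2.
\]
We also put $m_0=-1$ for every cube.

\begin{lemma}
\label{lAdm}
Let $E$ be a block.
\begin{itemize}
\item[(a)] Let $S'\subsetneq S$, let $C\subseteq\pi_{S'}(E)$ be a cube and let $j\in S'\cup\{0\}$. Then $m_j$ is admissible for $C_{S'-\{j\}}$.
\item[(b)] For distinct $i,j\in S$ we have $\nu_{i,j}\sim\nu_{j,i}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Condition (i) of Definition \ref{dAdm} and the case $J=\varnothing$ of (ii) concern Legendre symbols. They hold because the R\'edei matrix is constant and the primes of $C$ are $1$ modulo $4$. Every other symbol in (ii) and (iii) is the sum of an even number of values of one coefficient of lower order, so it vanishes.

(b) If $|S|=2$, both functions are entries of the R\'edei matrix and hence constant. Otherwise put $T=S-\{i,j\}$. The sums over a cube $C\subseteq E$ are $[m_i,m_j]_T$ and $[m_j,m_i]_T$. By (a) both $m_i$ and $m_j$ are admissible for $C_T$, so Theorem \ref{tRec}(a) applies.
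\end{proof}

\subsection{Reflection principles for the Artin pairing}
\label{ssRef}
Fix a R\'edei matrix with kernel $V$, and subspaces $A,B\subseteq V$ with $R\in B$. Let $\mathrm{Bil}(A,B)$ be the space of bilinear maps $A\times B\to\FF_2$ having $R$ in the right kernel. Let $F$ be a linear form on this space, written as
\begin{equation}
\label{eF}
F(\beta)=\sum_l\beta(b^l,a^l),\qquad b^l\in A,\quad a^l\in B.
\end{equation}
Suppose that $T\subseteq[r]$ has $k-1$ elements, and that each $v\in V$ has the same entry $\lambda(v)$ at all indices in $T$. For $v\in V$ put
\[
\hat v_0=\lambda(v),\qquad\hat v_i=v_i+\lambda(v)\quad(i\in[r]).
\]
Define $c_{i,j}=\sum_l\hat b^l_i\,\hat a^l_j$ for $0\leq i\leq r$ and $1\leq j\leq r$. Then $c_{i,j}=0$ if $i\in T$ or $j\in T$. Every row $(c_{i,j})_{j\in[r]}$ and every column $(c_{i,j})_{i\in[r]}$ lies in $V$.

\begin{mydef}
\label{dVar}
We call $S$ a set of \emph{variable indices} for $F$ in the following two cases, in which $s,t\in[r]-T$.
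\begin{itemize}
\item Case I: $S=T\cup\{s,t\}$ and $c_{s,t}\neq c_{t,s}$.
\item Case II: $S=T\cup\{s\}$, $c_{0,s}=1$, and $c_{s,j}=c_{j,s}$ for all $j\in[r]$.
\end{itemize}
In case II a block is \emph{fine} if $\nu_{s,i}$ and $\nu_{i,s}$ are constant on it for all $i\in T$. In case I every block is fine.
\end{mydef}

For the rest of this section $S$ is a set of variable indices, and $E$ is a fine block with the given R\'edei matrix.

\begin{prop}
\label{pLinear}
The spaces $A_k(x)$ and $B_k(x)$ are constant on $E$. If they equal $A$ and $B$, then
\[
F(\Art_{k,x})+\sum_{i,j}c_{i,j}\,\mu_{i,j}^T(x)\in\FF_2
\]
is constant on $E$.
\end{prop}

\begin{proof}
Take $x,x'\in E$ and put $\Delta=M(x')-M(x)$. Suppose that $\mu_{i,j}^J$ is not of lower order and that $|J|\leq k-2$. Then we are in case II, the indices $i,j\in S$ are distinct, and $J=S-\{i,j\}$ has $k-2$ elements. Since $E$ is fine, equation (\ref{eM}) gives
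\[
\Delta_{i,j}\equiv0\bmod2^{k-2}\quad\text{if }i,j\in T,\qquad\qquad\Delta_{i,j}\equiv0\bmod2^{k-1}\quad\text{otherwise}.
\]
If $i,j\notin T$, then all $\mu_{i,j}^J$ with $|J|\leq k-1$ and $J\neq T$ are of lower order. Consequently every $\tilde a\in\Z_2^r$ with even entries on $T$ satisfies $\Delta\tilde a\equiv0\bmod2^{k-1}$ and
\begin{equation}
\label{eDelta}
(\Delta\tilde a)_i\equiv2^{k-1}\sum_{j\in[r]-T}\big(\mu_{i,j}^T(x')-\mu_{i,j}^T(x)\big)\tilde a_j\bmod2^k\qquad\text{for }i\notin T.
\end{equation}

Let $2\leq m\leq k$. The space $B_m(x)\subseteq V$ is spanned by $R$ and by vectors $a$ that vanish on $T$. For such an $a$, a lift $\tilde a$ as in Proposition \ref{pArt} for $x$ is also one for $x'$. By symmetry $B_m(x)=B_m(x')$. If $m<k$, the vector $(e_0,\dots,e_r)$ is the same for $x$ and $x'$ as well. Induction on $m$, starting from $A_2=V$, gives $\Art_{m,x}=\Art_{m,x'}$ for $m<k$ and $A_k(x)=A_k(x')$.

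Finally, let $b\in A$ and $a\in B$, and apply Proposition \ref{pArt} to $a+\lambda(a)R$. Using $e_0=\sum_{i\geq1}e_i$, we get $\Art_{k,x}(b,a)=\sum_{i=0}^r\hat b_ie_i$. As $\hat b$ vanishes on $T$, equation (\ref{eDelta}) shows that
\[
\Art_{k,x'}(b,a)-\Art_{k,x}(b,a)=\sum_{i,j}\hat b_i\hat a_j\big(\mu_{i,j}^T(x')-\mu_{i,j}^T(x)\big).
\]
Now sum over the terms of (\ref{eF}).
\end{proof}

If $k=2$ and $T=\{i\}$, put $\eta(x)=\eta(x_i,x_s)$. If $k\geq3$, put $\eta(x)=0$.

\begin{theorem}
\label{tRef}
Suppose that $A_k(x)=A$ and $B_k(x)=B$ on $E$. Then, as functions of $x\in E$,
\[
F(\Art_{k,x})\sim\begin{cases}\nu_{s,t}&\text{in case I},\\ \nu_{s,0}+c_{s,s}\,\eta&\text{in case II}.\end{cases}
\]
\end{theorem}

\begin{proof}
A constant sums to zero over a cube, so we may drop the terms of lower order in Proposition \ref{pLinear}. In case I this leaves $c_{s,t}\nu_{s,t}+c_{t,s}\nu_{t,s}$, and Lemma \ref{lAdm}(b) finishes the proof.

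In case II put $v_j=c_{j,s}=c_{s,j}$ for $j\in[r]$. Then $v\in V$ vanishes on $T$, and we are left with
\[
\mu_{0,s}^T+v_s\,\mu_{s,s}^T+\sum_{j\in[r]-S}v_j\big(\mu_{j,s}^T+\mu_{s,j}^T\big).
\]
Let $C\subseteq E$ be a cube, pick $x\in C$ and put $z=\prod_jx_j^{v_j}$. The sum of the last expression over $C$ is
\begin{equation}
\label{eCubeSum}
[-1,m_s]_T+v_s[m_s,m_s]_T+[z,m_s]_T+[m_s,z]_T.
\end{equation}
Indeed, the primes $x_j$ with $j\notin S$ visibly give the required terms. If $v_s=1$, the factor $x_s$ of $z$ adds $[p_s,p_s']_T+[p_s',p_s]_T$, which turns $[m_s,m_s]_T$ into $[p_s,p_s]_T+[p_s',p_s']_T$.

We claim that $-1$, $m_s$ and $z$ are admissible for $C_T$. For $-1$ this is Lemma \ref{lAdm}(a). For $m_s$ and $z$, condition (i) holds because the R\'edei matrix is constant. The case $J=\varnothing$ of (ii) holds for $m_s$ for the same reason, and it holds for $z$ because $v$ lies in $V$ and vanishes on $T$. The other conditions involve coefficients $\mu_{i,j}^J$ with $\varnothing\neq J\subsetneq T$, $i\in T\cup\{0\}$ and $j\notin T$. Each of these is of lower order or reduces to $\nu_{i,s}$ with $i\in T$. It is therefore constant modulo $2$ on $E$, and its sum over $C_J$ vanishes. This proves the claim.

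By Theorem \ref{tRec}(a), the expression (\ref{eCubeSum}) equals $[m_s,-1]_T+v_s[m_s,m_s]_T$. The first term is the sum of $\nu_{s,0}$ over $C$. By parts (b) and (c), $[m_s,m_s]_T$ is the sum of $\eta$ over $C$.
\end{proof}

\section{Combinatorial results}
The only combinatorial tool that we need is the standard inequality between the cut norm and the box norm, see \cite{BNS,Gowers}. Let $P=\prod_{i\in S}P_i$ be a product of non-empty finite sets and let $f\colon P\to[-1,1]$. Put
\[
\|f\|=\sup\Big|\EE_{x\in P}\,f(x)\prod_{i\in S}u_i(x)\Big|,\qquad\Box f=\EE_{x^0,x^1\in P}\prod_{\omega\in\{0,1\}^S}f\big((x_i^{\omega_i})_{i\in S}\big).
\]
The supremum is over functions $u_i\colon P\to[-1,1]$ such that $u_i$ does not depend on $x_i$. Then $\|\cdot\|$ satisfies the triangle inequality, and it does not increase when $f$ is multiplied by such a $u_i$.

\begin{lemma}
\label{lBox}
We have $\|f\|^{2^{|S|}}\leq\Box f\leq\|f\|$.
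\end{lemma}

\begin{proof}
For the upper bound fix $x^1$. Each factor with $\omega\neq0$ is then independent of some coordinate of $x^0$. The lower bound is an equality if $|S|=1$. In general pick $s\in S$, and let $f_q$ be the restriction of $f$ to $x_s=q$. The Cauchy--Schwarz inequality in the other variables removes $u_s$ and gives $\|f\|^2\leq\EE_{q,q'}\|f_qf_{q'}\|$. Raise this to the power $2^{|S|-1}$. By convexity and induction the result is at most $\EE_{q,q'}\Box(f_qf_{q'})=\Box f$.
\end{proof}

We call $f$ \emph{uniform} if $\|f\|$ is negligible, or equivalently if $\Box f$ is negligible. For a block $E\subseteq P$ and $h\colon E\to\FF_2$, let $\iota_E(h)$ be the function equal to $(-1)^h$ on $E$ and to $0$ elsewhere. If $x_i^0=x_i^1$ for some $i$, the corresponding term of $\Box\,\iota_E(h)$ does not depend on $h$. Therefore
\begin{equation}
\label{eSame}
h\sim h'\text{ on }E\quad\Longrightarrow\quad\Box\,\iota_E(h)=\Box\,\iota_E(h').
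\end{equation}

\section{Equidistribution of the leading coefficients}
\subsection{Sums over primes}
\begin{lemma}
\label{lPrimes}
Let $K$ be a multiquadratic field of degree $2^{k-1}$. Let $\chi$ be a quadratic character of $G_K$ that is not the restriction of any $\chi_a$ with $a\in\Q^*$. Let $K'/K$ be the corresponding extension, and let $D$ be the absolute value of the discriminant of $K'$. If $\log D\ll\sqrt{\log N}$, then
\[
\sum_{\mathrm N\mathfrak q\leq N}(-1)^{\chi(\Frob\,\mathfrak q)}\ll N\exp(-\kappa\sqrt{\log N}),
\]
where $\mathfrak q$ runs over the primes of $K$ that are unramified in $K'$.
\end{lemma}

\begin{proof}
The prime number theorem for Hecke $L$-functions \cite[Theorems 5.13 and 5.35]{IK} bounds the corresponding sum with von Mangoldt weights by
\[
O\left(N^{\beta_0}+N(\log DN)^4\exp\left(\frac{-\kappa\log N}{\sqrt{\log N}+\log D}\right)\right),
\]
where the first term is present only if $L(\cdot,\chi)$ has an exceptional real zero $\beta_0$. By partial summation it is enough to show that $\beta_0<1-(4\cdot(2^k)!\log D)^{-1}$.

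Suppose not. Stark \cite[Lemmas 3 and 8]{Stark} proved that a real zero of $\zeta_{K'}$ in this range is simple, and is a zero of the zeta function of a quadratic subfield of $K'$. By our assumption on $\chi$, that subfield lies in $K$. Since $K/\Q$ is abelian, it follows that $\zeta_K(\beta_0)=0$. Then $\beta_0$ is a double zero of $\zeta_{K'}=\zeta_KL(\cdot,\chi)$, a contradiction.
\end{proof}

\subsection{Types}
\begin{mydef}
Two elements of $\cD-\{1\}$ have the same \emph{type} if they have the same number $r$ of prime factors, the same R\'edei matrix, and the same values of $x_i\bmod8$ and $\lfloor\cL\log x_i\rfloor$ for all $i\in[r]$. We regard a type as a subset $Y$ of $\cD$, and write $N_i$ for the largest value of $x_i$ on $Y$. An index $i$ is \emph{medium} if $\cL^{1/5}<\log N_i\leq2\cL^{2/5}$, and \emph{large} if $\log N_i>\cL^{4/5}$.
\end{mydef}

Given $S$, a type $Y\subseteq\cD(X)$ is the disjoint union of its maximal blocks. We view these as subsets of $P=\prod_{i\in S}[N_i]$.

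\begin{theorem}
\label{tUniform}
Let $Y\subseteq\cD(X)$ be a type. Let $S$ be as in Definition \ref{dVar}, with $s$ large and all other elements medium, and let $E$ be a maximal block in $Y$. In case I put $h=\nu_{s,t}$. In case II put
\[
h=\nu_{s,0}+\epsilon\,\eta+\sum_{j\in T}\epsilon_j\nu_{s,j}
\]
with arbitrary $\epsilon,\epsilon_j\in\FF_2$. Then $\iota_E(h)$ is uniform.
\end{theorem}

\begin{proof}
Put $S'=S-\{s\}$ and write the points of $P$ as $(y,q)$ with $q=x_s$. In both cases we may write $h=\epsilon\eta+\sum_{j\in S'\cup\{0\}}\epsilon_j\nu_{s,j}$, where $\epsilon=0$ unless we are in case II with $k=2$. Note that $\epsilon_j=1$ implies $S'-\{j\}\subseteq T$.

Let $E'\supseteq E$ be the set of $(y,q)$ such that $y\in\pi_{S'}(E)$, such that $q\equiv1\bmod4$ is a prime in $(N_s/2,N_s]$, and such that the symbols $(y_i/q)$ for $i\in S'$ are those prescribed by $Y$. Apart from conditions already imposed on $E'$, each condition defining $E$ omits one of the variables $x_i$ with $i\in S$. Hence
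\begin{equation}
\label{eCylinder}
\mathbf 1_E=\mathbf 1_{E'}\prod_{i\in S}u_i,
\end{equation}
where $u_i(x)$ indicates that $x$ agrees with a point of $E$ outside coordinate $i$.

\emph{Cube sums are Frobenius symbols.} Our choice of $\tau_q$ singles out one prime above $q$, and we need to average over all of them. For $g\in\Gamma$ we therefore define $h_g\colon E'\to\FF_2$ by the same formula as $h$, except that the $\nu_{s,j}$ are read off from the expansion (\ref{eMu}) of $g\,\partial_v(\tau_q)$ in place of $\partial_v(\tau_q)$. The term $\epsilon\eta$ is unchanged.

Let $C\subseteq\pi_{S'}(E)$ be a cube, and let $K$ be the multiquadratic field attached to $C_T$. For $\epsilon_j=1$, let $\phi_j$ be the map $\phi_{m_j}^\gamma$ of the cube $C_{S'-\{j\}}$. By Lemma \ref{lAdm}(a) and Proposition \ref{pExp}, it restricts to a quadratic character of $G_K$. If $\epsilon=1$, then $C=\{p,p'\}$ and we put $\xi=\sqrt{p/p'}$. Define a quadratic character of $G_K$ by
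\[
\chi_C=\epsilon\chi_\xi+\sum_j\epsilon_j\phi_j.
\]
If $C\times\{q\}\subseteq E'$, then $q$ splits completely in $K$. Equation (\ref{eExpand}) and Proposition \ref{pExp}(b) give
\begin{equation}
\label{eFrob}
\sum_{y\in C}h_g(y,q)=\chi_C(\tilde g\tau_q\tilde g^{-1})
\end{equation}
for any lift $\tilde g\in\cG$ of $g$. As $g$ runs over $\Gamma$, the element $\tilde g\tau_q\tilde g^{-1}$ is a Frobenius at each prime of $K$ above $q$ equally often.

\emph{Removing the conditions.} Suppose that $C\times\{q\}\subseteq E$. Then $[q,m_j]_J=0$ for all $J\subsetneq S'-\{j\}$. Indeed, for $J=\varnothing$ this says that $m_j$ is a square modulo $q$, and otherwise the symbol is the sum of an even number of values of a coefficient of lower order. By (\ref{eExpand}), the derivative of $\tau_q$ attached to $m_j$ and $C_{S'-\{j\}}$ is a multiple of $\cN$, so it is fixed by $g$. Hence (\ref{eFrob}) does not depend on $g$ in this situation.

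Replace the factor $[N_s]$ of $P$ by $[N_s]\times\Gamma$, and put $f(y,(q,g))=\mathbf 1_{E'}(y,q)(-1)^{h_g(y,q)}$. The previous paragraph, Lemma \ref{lBox} and equation (\ref{eCylinder}) give in turn
\[
\Box\,\iota_E(h)=\Box(f\mathbf 1_E)\leq\|f\mathbf 1_E\|\leq\|f\|.
\]
It therefore suffices to show that
\[
\Box f=\EE_{y^0,y^1}\bigg(\EE_{q,g}\prod_{\omega\in\{0,1\}^{S'}}f\big((y_i^{\omega_i})_{i\in S'},(q,g)\big)\bigg)^2
\]
is negligible.

\emph{The character sum.} The pairs with $y_i^0=y_i^1$ for some $i$ contribute at most $\sum_{i\in S'}1/N_i$, which is negligible. For the other pairs put $C=\prod_i\{y_i^0,y_i^1\}$. The inner average vanishes unless $C\subseteq\pi_{S'}(E)$, and then (\ref{eFrob}) shows that it equals
\[
\frac1{N_s[K:\Q]}\sum_{q:\,C\times\{q\}\subseteq E'}\ \sum_{\mathfrak q\mid q}(-1)^{\chi_C(\Frob\,\mathfrak q)}.
\]
We detect the congruence conditions on $q$ with the characters $\chi_a$, where $a$ is a product of $-1$ and primes of $C$. The primes of $K$ of degree greater than one number $O(\sqrt{N_s})$. We are left with $O(1)$ sums of characters $\chi_C+\chi_a$ over the primes of $K$ with norm in $(N_s/2,N_s]$. The corresponding fields have degree at most $2^k$ and are unramified outside $2$ and the primes of $C$. So their discriminants satisfy $\log D\ll\cL^{2/5}\leq\sqrt{\log N_s}$.

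Lemma \ref{lPrimes} completes the proof once we know that $\chi_C$ is not the restriction of a quadratic character of $G_\Q$. Such a restriction is ramified at all or none of the primes above a given rational prime. It is also unramified above every odd prime that ramifies in $K$. We now use Proposition \ref{pExp}(b). In case I, the character $\chi_C$ is ramified at exactly one of the $2^{k-1}\geq2$ primes above $y_t^0$. In case II with $\epsilon=0$, it is ramified at exactly one of the $2^{k-1}$ primes above $2$. If $\epsilon=1$, it is ramified above $p$, because $\chi_\xi$ is and the $\phi_j$ are not.
\end{proof}

\section{\texorpdfstring{Proof of Theorem \ref{tPell}}{Proof of Theorem 1.1}}
Let $\cD_n(X)$ be the set of $d>1$ in $\cD(X)$ for which the narrow class group of $\Q(\sqrt d)$ has $4$-rank $n$. Equivalently, $\dim V(x)=n+1$. Fouvry and Kl\"uners \cite[Corollary 2]{FK} proved that
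\begin{equation}
\label{eFK}
\lim_{X\to\infty}\frac{|\cD_n(X)|}{|\cD(X)|}=\alpha_n,\qquad\alpha_n=\alpha\prod_{j=1}^n\frac1{2^j-1}.
\end{equation}
They order the fields by discriminant, but their result holds for odd and even discriminants separately, which gives (\ref{eFK}). By an identity of Euler we have $\sum_{n\geq0}\alpha_n=1$. We will combine (\ref{eFK}) with the following equidistribution theorem.

\begin{theorem}
\label{tArt}
Fix $k\geq2$ and $n\geq0$. For every $r$ and all subspaces $A,B\subseteq\FF_2^r$ with $R\in B$, let a function $\Phi\colon\mathrm{Bil}(A,B)\to[-1,1]$ be given, and write $\overline\Phi(A,B)$ for its mean. Then
\[
\sum_{x\in\cD_n(X)}\Big(\Phi(\Art_{k,x})-\overline\Phi(A_k(x),B_k(x))\Big)\ll\frac{|\cD(X)|}{(\log X)^{1/50}}.
\]
\end{theorem}

\begin{proof}[Proof that Theorem \ref{tArt} implies Theorem \ref{tPell}]
For a non-zero subspace $A\subseteq\FF_2^r$ put $w(A)=\mathbf 1_{R\in A}/(|A|-1)$. This is the probability that a random non-zero vector of $A$ equals $R$. Let $\dim A=\dim B$ and let $\beta\in\mathrm{Bil}(A,B)$ be uniformly random. Its left kernel $A'$ is non-zero, and the distribution of $A'$ is invariant under $\mathrm{GL}(A)$. A random non-zero vector of $A'$ is thus uniformly distributed in $A-\{0\}$, so $\EE\,w(A')=w(A)$. Its right kernel $B'$ satisfies
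\[
\EE(|B'|-2)=\frac{|B|-2}{|A|}\leq\frac{|B|-2}2.
\]
We apply Theorem \ref{tArt} to these two functions of $\beta$, suitably scaled, at the levels $2,\dots,k-1$. Since $A_2=B_2=V$, we obtain for fixed $k$ and $n$
\[
\sum_{x\in\cD_n(X)}w(A_k(x))=\frac{|\cD_n(X)|}{2^{n+1}-1}+o(|\cD(X)|),\qquad\sum_{x\in\cD_n(X)}(|B_k(x)|-2)\leq(2^{n+3-k}+o(1))|\cD(X)|.
\]
If $|B_k(x)|=2$, then $w(A_k(x))=\mathbf 1_{x\in\cD^-}$ by (\ref{eCriterion}). The number of other $x$ is bounded by the second sum. Letting first $X$ and then $k$ tend to infinity, we find that
\[
\lim_{X\to\infty}\frac{|\cD^-\cap\cD_n(X)|}{|\cD(X)|}=\frac{\alpha_n}{2^{n+1}-1}=\alpha_{n+1}.
\]
We may sum this over $n$ because the densities in (\ref{eFK}) add up to $1$. The result is $\sum_{n\geq1}\alpha_n=1-\alpha$.
\end{proof}

\subsection{Genericity}
\begin{mydef}
A type $Y$ with $\dim V=n+1$ is \emph{generic} if $Y\subseteq\cD(X)$, if $r\leq\log\cL$, and if every non-zero $v\in V$ has $v_i=1$ for at least $k2^{n+1}$ medium indices and at least one large index.
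\end{mydef}

We show that most integers have generic type by a first moment computation in the manner of \cite{HB,FK}. It uses two classical estimates. First, if $f$ is multiplicative and supported on squarefree integers, with $0\leq f(p)\leq2$, then \cite[Theorem 01]{HT} gives
\begin{equation}
\label{eMult}
\sum_{m\leq Z}f(m)\ll\frac Z{\log Z}\exp\bigg(\sum_{p\leq Z}\frac{f(p)}p\bigg)\qquad(Z\geq2).
\end{equation}
Second, by \cite[Lemma 4]{HB} there is an absolute $\delta>0$ such that
\begin{equation}
\label{eBilinear}
\sum_{m,l}f_1(m)f_2(l)\left(\frac lm\right)\ll Z_1Z_2\min(Z_1,Z_2)^{-\delta}
\end{equation}
whenever $|f_1|,|f_2|\leq1$. The sum is over odd squarefree $m\in(Z_1,2Z_1]$ and $l\in(Z_2,2Z_2]$ with $ml\leq Z$, and the bound is uniform in $Z$.

\begin{prop}
\label{pGeneric}
All but $O(X\cL^{-13/25})$ elements of $\cD_n(X)$ have generic type.
\end{prop}

\begin{proof}
Write $\omega(d)$ for the number of prime factors of $d$. By (\ref{eMult}) we have $\sum_{d\in\cD(X)}2^{\omega(d)}\ll X$, so only $O(X\cL^{-\log2})$ elements have $r>\log\cL$. Two integers of the same type have ratio at most $e^{r/\cL}$. Hence the types with $r\leq\log\cL$ that are not contained in $\cD(X)$ account for $O(X\cL^{-1}\log\cL)$ elements.

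Let $I$ be the set of primes with $\cL^{1/5}<\log p\leq\cL^{2/5}$, or the set of primes with $\cL^{4/5}<\log p\leq\cL$. Let $\omega_I$ count prime factors in $I$. A non-zero $v\in V(x)$ gives a factorization $d=ab$, with $a=\prod_ix_i^{v_i}>1$, such that $(a/p)=1$ for all odd $p\mid b$ and $(b/p)=1$ for all odd $p\mid a$. It suffices to prove that
\begin{equation}
\label{eMoment}
\sum_{(a,b)}2^{-\omega_I(a)}\ll X\cL^{-13/25},
\end{equation}
where the sum is over all such factorizations of elements of $\cD(X)$. Put $Q=\exp(\cL^{1/100})$. Write $a=a_0a'$ and $b=b_0b'$, where $a_0$ and $b_0$ collect the prime factors up to $Q$. Let $f$ be multiplicative with $f(p)=2$ for $p\leq Q$, with $f(p)=3/4$ for $p\in I$, and with $f(p)=1$ otherwise. By (\ref{eMult}),
\begin{equation}
\label{ef}
\sum_{d\in\cD(X)}f(d)\ll X\cL^{-1+\frac12(1+\frac1{100}-\frac1{20})}=X\cL^{-13/25}.
\end{equation}

\emph{Terms with $b'=1$.} These contribute at most $f(d)$ for each $d$, so (\ref{ef}) applies.

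\emph{Terms with $a'=1$.} A non-principal real Dirichlet character $\chi$ modulo $m$ satisfies
\[
\sum_{p\leq X}\frac{\chi(p)}p=\log L(1+\cL^{-1},\chi)+O(1)\leq\log\log m+O(1).
\]
So the sum of $1/p$ over the primes $p\leq X$ with $(-1/p)=(a/p)=1$ is at most $\frac14\log\cL+\frac12\log\log4a+O(1)$. For $a\leq\sqrt X$, equation (\ref{eMult}) now shows that there are $O(X\cL^{-3/4}a^{-1}\log a)$ choices for $b$. For $a>\sqrt X$ this bound is trivial. The sum of $a^{-1}\log a$ over squarefree $a$ with $a'=1$ is $O((\log Q)^2)$. These terms therefore contribute $O(X\cL^{-3/4+1/50})$.

\emph{Terms with $a',b'>1$.} We keep only the conditions at primes greater than $Q$. By quadratic reciprocity their indicator function is
\[
2^{-\omega(a'b')}\sum_{\substack{a'=a_1a_2\\ b'=b_1b_2}}\left(\frac b{a_1}\right)\left(\frac a{b_1}\right)=2^{-\omega(a'b')}\sum_{\substack{a'=a_1a_2\\ b'=b_1b_2}}\left(\frac{b_0b_2}{a_1}\right)\left(\frac{a_0a_2}{b_1}\right).
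\]
Consider first the terms with $a_1,b_2>1$, so that $a_1,b_2>Q$. Fix the other four variables and apply (\ref{eBilinear}) to $a_1$ and $b_2$ in dyadic ranges; the Jacobi symbol itself enforces their coprimality. These terms contribute $O(X\cL^6Q^{-\delta})$ in total. Among the other terms, those with $a_2,b_1>1$ are bounded in the same way. Since $a',b'>1$, only the two terms $a_1=b_1=1$ and $a_2=b_2=1$ remain. For a given $d$, each contributes at most
\[
2^{-\omega(a'b')}\sum_{a\mid d}2^{-\omega_I(a)}=f(d),
\]
where we note that $a'b'$ depends only on $d$. Now (\ref{ef}) gives (\ref{eMoment}).
\end{proof}

\subsection{Finishing the proof}
\begin{theorem}
\label{tF}
Let $Y$ be a generic type, let $A,B\subseteq V$ be subspaces with $R\in B$, and let $F$ be a non-zero linear form on $\mathrm{Bil}(A,B)$. Then
\[
\sum_{\substack{x\in Y\\ A_k(x)=A,\ B_k(x)=B}}(-1)^{F(\Art_{k,x})}\ll X\exp(-\kappa\cL^{1/5}).
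\]
\end{theorem}

\begin{proof}[Proof that Theorem \ref{tF} implies Theorem \ref{tArt}]
Since $X\cL^{-13/25}\asymp|\cD(X)|\cL^{-1/50}$, Proposition \ref{pGeneric} allows us to restrict to generic types. There are $\exp(O((\log\cL)^2))$ of these, and each has $O(1)$ pairs $(A,B)$. By Fourier expansion on $\mathrm{Bil}(A,B)$, the function $\Phi-\overline\Phi(A,B)$ is a combination of $O(1)$ functions $(-1)^F$ with $F\neq0$ and bounded coefficients. So the generic types contribute $O(X\exp(-\kappa\cL^{1/5}))$ in total.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tF}]
We first choose variable indices. Write $F$ as in (\ref{eF}), with the $a^l$ linearly independent modulo $R$ and with $b^1\neq0$. There are at least $k2^{n+1}$ medium indices $i$ with $b_i^1=1$, and only $2^{n+1}$ linear forms on $V$. So there is a set $T$ of $k-1$ such indices for which the forms $v\mapsto v_i$ all equal the same $\lambda$. We adopt the notation of Subsection \ref{ssRef}. Since $\lambda(b^1)=1$, the vector
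\[
(c_{0,j})_{j\in[r]}=\sum_l\lambda(b^l)\big(a^l+\lambda(a^l)R\big)\in V
\]
is non-zero. Hence there is a large index $s$ with $c_{0,s}=1$. Now consider $(c_{s,j}+c_{j,s})_{j\in[r]}\in V$, which vanishes on $T$. If this vector is zero, we are in case II. If not, it is non-zero at a medium index $t\notin T$, and we are in case I.

Let $E$ be a maximal block in $Y$. In case I the block $E$ is fine, and $\iota_E(\nu_{s,t})$ is uniform by Theorem \ref{tUniform}. In case II we split $E$ into at most $4^{k-1}$ fine blocks $E_1$ according to the values of $\nu_{s,j}$ and $\nu_{j,s}$ for $j\in T$. By orthogonality, $\iota_{E_1}(\nu_{s,0}+c_{s,s}\eta)$ is an average of functions
\[
\pm\,\iota_E\Big(\nu_{s,0}+c_{s,s}\eta+\sum_{j\in T}(\epsilon_j\nu_{s,j}+\epsilon_j'\nu_{j,s})\Big),\qquad\epsilon_j,\epsilon_j'\in\FF_2.
\]
By Lemma \ref{lAdm}(b) and (\ref{eSame}), replacing $\nu_{j,s}$ by $\nu_{s,j}$ does not change $\Box$. So each of these functions is uniform by Theorem \ref{tUniform}, and so is their average.

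In both cases $Y$ is now partitioned into fine blocks $E_1$, on each of which $A_k$ and $B_k$ are constant by Proposition \ref{pLinear}. If these spaces are $A$ and $B$, then Theorem \ref{tRef} and (\ref{eSame}) show that $\iota_{E_1}(F(\Art_{k,x}))$ is uniform. In particular
\[
\sum_{x\in E_1}(-1)^{F(\Art_{k,x})}\ll\exp(-\kappa\cL^{1/5})\prod_{i\in S}N_i.
\]
There are $O(r^{k+1})$ coefficients of lower order, so the number of blocks $E_1$ is at most $\exp(O(r^{k+1}))\prod_{i\in[r]-S}N_i$. The theorem follows, because $r\leq\log\cL$ and $\prod_{i\in[r]}N_i\leq Xe^{r/\cL}\leq2X$.
\end{proof}

\end{document}
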